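\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}{Corollary}[thmx]

\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\ve}{\varepsilon}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Ex}{\mathrm{Ex}}

\title{Mañé's conjecture for expansive geodesic flows\\ without contractible closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture attributed to Mañé asserts that a closed Riemannian manifold with expansive geodesic flow has no conjugate points. It is known for surfaces. We prove it in every dimension for all metrics without contractible closed geodesics, a condition that is also necessary for the conclusion. Nothing is assumed about curvature, shadowing or the structure of stable sets. The proof replaces the boundary operator of a space of broken geodesics by an isomorphic one that only connects nearby orbits. Whether an expansive geodesic flow can have a contractible closed geodesic remains open, and the conjecture is reduced to this question.
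\end{abstract}

\tableofcontents

\section{Introduction}

Given a closed, connected Riemannian manifold $(M,g)$, a classical problem is to decide which dynamical properties of the geodesic flow exclude conjugate points. The model result is Klingenberg's theorem \cite{Kl74}, according to which the Anosov property does; see \cite{AM} for its history and a complete Morse theoretic proof. In \cite{Ma}, Mañé showed that a continuous invariant Lagrangian subbundle is enough. In the other direction, Ruggiero \cite{Ru91} identified the Anosov metrics as the $C^2$-interior of the metrics without conjugate points.

It is natural to ask how far the Anosov property can be weakened. Partially hyperbolic geodesic flows that are not Anosov were first constructed by Carneiro and Pujals \cite{CP}. De Jesus, Piñeyrúa and Romaña showed that such flows may have conjugate points \cite{JPR1}, even when they are robustly transitive \cite{JPR2}. They also produced expansive non-Anosov examples, which have no conjugate points. Expansivity is the topological counterpart of the Anosov property, and the expected answer for it is the following conjecture, attributed to Mañé (see \cite{Ru96} and the introduction of \cite{JPR1}).

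\begin{conjecture}\label{conj}
If the geodesic flow of a closed Riemannian manifold is expansive, then the manifold has no conjugate points.
\end{conjecture}

Paternain \cite{Pa} proved the conjecture for surfaces, using the stable and unstable foliations of expansive flows on three-manifolds. In higher dimensions there is no such structure theory. The only result we know of there is perturbative: Ruggiero \cite{Ru96} treated flows near an expansive geodesic flow without conjugate points. For this reason the theory of expansive geodesic flows \cite{Ru94,Ru96,Ru97} takes the absence of conjugate points as a standing hypothesis. We show that this hypothesis follows from a much weaker one, which only concerns the homotopy classes of the closed orbits.

\begin{thmx}\label{thmA}
Let $(M,g)$ be a closed, connected, smooth Riemannian manifold of dimension $n\geq2$ with expansive geodesic flow. Then $g$ has no conjugate points if and only if it has no contractible closed geodesic.
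\end{thmx}

The ``only if'' part is immediate. Theorem \ref{thmA} does not settle Conjecture \ref{conj} completely, since we do not exclude expansive geodesic flows with a contractible closed geodesic. It shows that these are the only possible counterexamples. Together with Ruggiero's theorems it gives the following corollary.

\begin{corox}\label{cor1}
An expansive geodesic flow on a closed, connected manifold without contractible closed geodesics has a local product structure and dense periodic orbits. It is also topologically transitive and topologically stable.
\end{corox}

We also obtain a local statement in the spirit of \cite{Ru96}. The initial metric need not be expansive, and the neighborhood does not depend on any expansivity constant. It applies to deformations that are $C^1$-small and $C^2$-large, like those of \cite{CP,JPR1}.

\begin{corox}\label{cor2}
Let $g_0$ be a metric without conjugate points on a closed manifold with Gromov hyperbolic fundamental group. Then Conjecture \ref{conj} holds for all smooth metrics in a $C^1$-neighborhood of $g_0$.
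\end{corox}

Let us describe the idea. In the Morse theory of long paths, a gradient line can jump from one geodesic to a distant one. Expansivity forbids this when the length drops by less than a small number $\ve$, but we need to handle drops of a large fixed size $E$. We cut the path space into slabs of thickness $\ve$ and rebuild the boundary operator, one slab at a time, so that it never jumps. The obstructions are homology classes in a space of \emph{pairs} of paths with the same endpoints. They vanish because two geodesics with the same initial and final vectors coincide. Expansivity repairs, after each step, the loss of control caused by composing operators. The new operator shows that the almost minimizing geodesics carry the fundamental class of the unit tangent bundle, so all geodesics minimize.

The finite dimensional model is a variant of the classical one \cite{Mi}. Induction on action is modeled on the obstruction theory of Fukaya, Oh, Ohta and Ono \cite{FOOO} and on Guillermou's passage from small to large action in sheaf quantization \cite{Gu}. Operators with small support come from controlled topology \cite{Qu}. We use no result from these three theories.

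The paper is organized as follows. Section \ref{prelim} introduces polygons and the way we compare them. In Section \ref{global} we show that the universal cover is Gromov hyperbolic and construct a continuous family of almost minimizing paths. Section \ref{pairs} contains the main geometric argument, which deforms pairs of polygons. In Section \ref{algebra} we construct the new boundary operator. Finally, in Section \ref{final} we prove Theorem \ref{thmA} and its corollaries.

\section{Preliminaries}\label{prelim}

Throughout, $\tM$ is the universal cover of $M$ and $\Gamma$ is the deck group. We write $B=(\tM\times\tM)/\Gamma$, and $\Delta\subset B$ for the image of the diagonal. After rescaling, the injectivity radius of $M$ exceeds $10^3$ and its sectional curvatures have absolute value less than $10^{-6}$. The \emph{excess} of a curve in $\tM$ is its length minus the distance between its endpoints. It is superadditive under concatenation. Chains and homology have coefficients in $\mathbb Z/2$.

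\subsection{Expansive geodesic flows}

The geodesic flow $g_t$ on $T^1M$ is \emph{expansive} \cite{BW} if for every $\tau>0$ there is $c>0$ with the following property: if $d(g_tv,g_{s(t)}w)\leq c$ for all $t\in\R$, where $s$ is continuous and $s(0)=0$, then $w=g_tv$ for some $|t|<\tau$. Geodesics that stay close and have the same orientation have close tangent vectors. Hence we can fix $c\in(0,1/10)$ such that:

\begin{itemize}
\item[(E)] If $\gamma_1,\gamma_2$ are unit speed geodesics of $\tM$ and $d(\gamma_1(t),\gamma_2(s(t)))\leq c$ for all $t$, where $s$ is an increasing homeomorphism of $\R$, then $\gamma_2(s(0)+\cdot)=\gamma_1(\tau+\cdot)$ for some $|\tau|\leq c$.
\end{itemize}
Until the end of the proof of Theorem \ref{thmA} we assume (E) and
\begin{itemize}
\item[(H)] $\tM$ contains no closed geodesic.
\end{itemize}

\subsection{Polygons and matchings}

Fix $0<\delta\leq\min\{10^{-4},c/100\}$. A \emph{polygon} is a curve $x$ in $\tM$ whose restriction to each interval $[i,i+1]$ of its domain, $i\in\mathbb Z$, is a geodesic. Its vertices are the points $x_i=x(i)$. It is \emph{$\nu$-straight} if its speed is within $\nu$ of $1$ and its velocity jumps by at most $\nu$ at each vertex.

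An \emph{$r$-matching} of $x$ with $y$ on an interval $I$ is a continuous, strictly increasing function $\theta$ with $d(x(t),y(\theta(t)))\leq r$ for all $t\in I$. Its \emph{shift} is $\sup_I|\theta(t)-t|$. For $\nu$-straight polygons with $\nu\leq\delta/1000$, and for $\delta/2\leq r\leq30\delta$, we have the following elementary facts.

\begin{itemize}
\item[(M1)] An $r$-matching satisfies $|\theta(t)-\theta(t')-(t-t')|\leq100\delta$ whenever $|t-t'|\leq10$.
\item[(M2)] Two $r$-matchings on $I$ that differ by at most $1/2$ at one point differ by at most $100\delta$ everywhere. We then call them \emph{equivalent}.
\item[(M3)] If $d(x(i),y(s_i))\leq r$ and $|s_{i+1}-s_i-1|\leq1/2$ for all integers $i$ in a range, then the linear interpolation of $i\mapsto s_i$ is a $2r$-matching.
\end{itemize}

The next lemma is the usual uniform version of expansivity.

\begin{lemma}\label{improve}
There are $\nu\in(0,\delta/1000)$ and $R_0\in\mathbb N$ such that every $20\delta$-matching $\theta$ of $\nu$-straight polygons on $[a,b]$ is equivalent on $[a+R_0,b-R_0]$ to a $\delta$-matching.
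\end{lemma}

\begin{proof}
By (M1) and (M3) it suffices to find, for each integer $i\in[a+R_0-1,b-R_0+1]$, a number $s_i$ with $|s_i-\theta(i)|\leq1/10$ and $d(x(i),y(s_i))\leq\delta/2$. Suppose that this fails along a sequence with $\nu\to0$ and $R_0\to\infty$. Translate the parameters so that $i=\theta(i)=0$, move $x(0)$ into a fundamental domain, and replace $\theta$ by its linear interpolation. In the limit we obtain two geodesics with a $40\delta$-matching on $\R$. By (E), the second passes through the initial point of the first at a time of absolute value at most $c<1/10$. This is a contradiction.
\end{proof}

\subsection{The space of polygons}\label{space}

Let $E\geq1$ be an integer and let $\nu$ be given by Lemma \ref{improve}. Put $\eta=\nu/100$. Choose $\ve\leq\eta^2/200$ such that $K=E/\ve$ is an integer, and put
\[
t_0=20\ve/\eta\leq\eta/10 .
\]
The number of edges $m\geq E/\eta$ will be chosen later, and none of the constants above depends on it.

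Let $X$ be the manifold of polygons $x:[0,m]\to\tM$ whose edge lengths $d_i=d(x_{i-1},x_i)$ are less than $3$, modulo $\Gamma$. The edges are taken minimizing, so $x$ is determined by its vertices. We measure tangent vectors and distances in $X$ by the maximum over the vertices. Let $\pi:X\to B$ be the endpoint map. With $\mathsf p=2m^2$, define
\[
S(x)=m\Big(\frac1m\sum_{i=1}^m d_i^{\mathsf p}\Big)^{1/\mathsf p}.
\]
Then $\len(x)\leq S(x)\leq m\max_i d_i$. The function $S$ is smooth where it is positive, and $\{S\leq m+E+1\}$ is compact.

Put $T_i=\partial S/\partial d_i=(md_i/S)^{\mathsf p-1}$, and let $u_i^-,u_i^+$ be the incoming and outgoing unit tangents at $x_i$. The gradient of $S$ is $-T_1u_0^+$ at $x_0$, it is $T_mu_m^-$ at $x_m$, and it is the \emph{kink}
\[
k_i=T_iu_i^--T_{i+1}u_i^+
\]
at an interior vertex. Let $\kappa(x)=\sum_i|k_i|$. The numbers $T_i^{\mathsf p/(\mathsf p-1)}$ have mean $1$ and $|T_i-T_{i+1}|\leq|k_i|$, so $|T_i-1|\leq\kappa(x)$. In particular, if $\kappa(x)=0$ then $x$ is a geodesic of length $S(x)$. As the endpoints are free, $S$ has no positive critical value.

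We call $x$ \emph{taut} if $m\leq S(x)\leq m+E$ and $\kappa(x)\leq\eta$. For a taut polygon the angle at $x_i$ is at most $3|k_i|$, and $|d_i-S/m|\leq m^{-2}$. Therefore
\begin{equation}\label{arclength}
\Big|\len\big(x|_{[s,t]}\big)-(t-s)\frac{S(x)}m\Big|\leq\frac1m .
\end{equation}
Every polygon within distance $\eta$ of a taut one is $\nu$-straight.

Put $L_j=m+j\ve$. For $0\leq j<K$ the \emph{slab} $A_j=\{L_j\leq S\leq L_{j+1}\}$ is a compact manifold with lower boundary $\partial_-A_j$ and upper boundary $\partial_+A_j$. Let $A=\bigcup_jA_j$. A partition of unity gives a compactly supported vector field $Z$ on $X$, tangent to the fibers of $\pi$, with
\[
|Z|\leq1,\qquad dS(Z)\leq0,\qquad dS(Z)\leq-\eta/2\ \text{ on }A\cap\{\kappa\geq\eta\}.
\]
Let $\Phi_t$ be its flow. An orbit segment of duration $t_0$ inside a slab must contain a taut polygon. Let $N_j$ be the set of $x\in A_j$ whose orbit contains a taut element of $A_j$. We conclude:

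\begin{itemize}
\item[(N)] $N_j$ is compact and lies within distance $t_0$ of the taut polygons. An orbit segment in $A_j$ lies in $N_j$ if it meets $N_j$ or if it has duration $t_0$.
\end{itemize}

\section{The universal cover is hyperbolic}\label{global}

By the minimax argument of Lyusternik and Fet (see \cite{Kl78}), a nontrivial element of $\pi_k(M)$, $k\geq2$, forces a contractible closed geodesic. Hence (H) implies that $\tM$ is contractible. For metrics without conjugate points the next result is due to Ruggiero \cite{Ru94}.

\begin{proposition}\label{hyp}
$\tM$ is Gromov hyperbolic.
\end{proposition}

\begin{proof}
We claim that, for some $j\in\mathbb N$, every closed curve of length at least $2j$ has a subarc of length at most $j$ and excess greater than $1/j$. Replacing such subarcs by segments cuts a closed curve of length $L$ into at most $jL+1$ loops of length at most $2j$. This linear isoperimetric inequality implies hyperbolicity \cite[III.H.2.9]{BH}.

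Suppose that for each $j$ some closed curve violates the claim. Divide it into equal arcs, whose number is the integer part of its length. At the $i$-th division point place the closed geodesic $(n-1)$-disc $D_i$ of radius $r=c/2$ orthogonal to the segment towards the next point. Take a shortest closed polygon $y$ with $y_i\in D_i$ for all $i$. If every $y_i$ were interior to $D_i$, the first variation formula would make $y$ a closed geodesic. So we may assume that $y_0\in\partial D_0$.

Translate by $\Gamma$ and let $j\to\infty$. We obtain a minimizing line $\gamma$ and a bi-infinite polygon $y$, with $y_i$ in the disc of radius $r$ orthogonal to $\gamma$ at $\gamma(i)$. Put $r_i=d(y_i,\gamma(i))$, so that $r_0=r$. Comparing with the polygon through the division points gives $\len(y|_{[a,b]})\leq b-a+r_a+r_b$. Thus $y|_{[a,b]}$ has excess at most $2(r_a+r_b)\leq4r$.

By superadditivity, the excess of subarcs of $y$ tends to zero as they go to either end. So any limit of translates of $(\gamma,y)$ along $|i|\to\infty$ is a pair of $c$-close geodesics. They coincide by (E), and hence $r_i\to0$. The bound $2(r_a+r_b)$ now shows that $y$ has zero excess. Then $y$ coincides with $\gamma$ by (E), which contradicts $r_0=r$.
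\end{proof}

We parametrize rectifiable paths on $[0,1]$ with constant speed, and say that they converge if they converge uniformly and their lengths converge. Concatenation and restriction are then continuous.

\begin{proposition}\label{combing}
There are $E_0\in\mathbb N$ and a continuous $\Gamma$-equivariant family of paths $\sigma(p,q)$ from $p$ to $q$, $(p,q)\in\tM\times\tM$, all of excess at most $E_0$.
\end{proposition}

\begin{proof}
As $\tM$ is contractible, there is a continuous equivariant family $\sigma_0(p,q)$ with $\sigma_0(p,p)$ constant. By cocompactness its lengths are bounded in terms of $d(p,q)$.

Triangulate $B$ by simplices of diameter less than $1$. We define $\sigma$ by induction on skeleta, starting with minimizing segments at the vertices. Take a lifted simplex on whose boundary $\sigma$ is defined with excess at most $C$, and let $\gamma$ be the segment of one of its vertices. Each boundary path $w$ is a $(1,C)$-quasigeodesic. By Proposition \ref{hyp} and the Morse lemma \cite[III.H.1.7]{BH}, $d(w(s),\gamma(s))$ is bounded in terms of $C$. The paths
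\[
\gamma|_{[0,s]}*\sigma_0(\gamma(s),w(s))*w|_{[s,1]},\qquad0\leq s\leq1,
\]
therefore have bounded excess. We precede this homotopy by growing the first connecting path, and follow it by retracting the last one. This deforms $w$ to $\gamma$, continuously in $w$, with bounded motion of the endpoints. Regard the simplex as a cone on its boundary, use this deformation along the rays, and correct the endpoints with $\sigma_0$. The new bound on the excess depends only on $C$, and the induction has $2n$ steps.
\end{proof}

\section{Pulling pairs of polygons apart}\label{pairs}

Let $P=\{(x,y)\in X\times X:\pi(x)=\pi(y)\}$. We always lift such a pair to $\tM$ with common endpoints. Put $P_{ij}=P\cap(A_i\times A_j)$ and $J_a=[a,m-a]$.

\begin{definition}
A compact set $Q\subset P_{ij}$ is \emph{$\ell$-controlled} if $Q\subset N_i\times N_j$ and every pair in $Q$ has a $\delta$-matching on $J_\ell$ with shift at most $\ell$.
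\end{definition}

The \emph{exit set} of $A_i\times A_j$ is
\[
\Ex=(\partial_+A_i\times A_j)\cup(A_i\times\partial_-A_j).
\]
For a compact $Q\subset A_i\times A_j$, let $[Q]$ be the pointed space $(Q\cup\Ex)/\Ex$. A flow on pairs is \emph{monotone} if it does not decrease $S(x)$ and does not increase $S(y)$. Such a flow induces continuous deformations of these spaces, in which a pair goes to the base point once it reaches $\Ex$. An example is
\[
F_t(x,y)=(\Phi_{-t}x,\Phi_ty).
\]
The goal of this section is the following result. It is essential that $\Lambda(\ell)$ does not depend on $m$.

\begin{proposition}\label{vanishing}
For every $\ell\in\mathbb N$ there is an integer $\Lambda(\ell)\geq\ell$ such that, for all sufficiently large $m$ and all $i\geq j+2$:
\begin{enumerate}
\item $[P_{ij}]$ is contractible.
\item Every $\ell$-controlled set $Q\subset P_{ij}$ lies in a $\Lambda(\ell)$-controlled set $Q'$ such that the inclusion $[Q]\to[Q']$ is null-homotopic.
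\end{enumerate}
\end{proposition}

Fix $i\geq j+2$ and put $\rho(x,y)=S(x)-S(y)$. On $P_{ij}$ this function is positive and varies by at most $2\ve$.

\subsection{Moves}\label{moves}

A \emph{move} at a pair is a tangent vector to $P$ of one of three kinds:
\begin{itemize}
\item a displacement of interior vertices of $x$ with $dS(x)>0$;
\item a displacement of interior vertices of $y$ with $dS(y)<0$;
\item a displacement of a common endpoint with $dS(x)>0>dS(y)$.
\end{itemize}
Its \emph{gain} is its image under $d\rho$. A move extends to a local field of moves that displace the same vertices. A nonzero kink gives a move of a single vertex. If $x,y$ are taut and their unit tangents $u,u'$ at an endpoint differ, then displacing that endpoint along $\pm(u-u')$ is a move. With norm $1$, its gain is at least $|u-u'|/2$.

\begin{proof}[Proof of item 1 of Proposition \ref{vanishing}]
A pair in $P_{ij}$ with no move consists of two geodesics of different lengths with the same initial vector and the same final vector. This contradicts (H). A partition of unity therefore gives a monotone flow along which $\rho$ has positive derivative on the compact set $P_{ij}$. It takes $[P_{ij}]$ to the base point in finite time.
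\end{proof}

For item 2 we choose the moves with care. Call a pair in $P_{ij}$ \emph{tight} if $\kappa(x),\kappa(y)\leq\eta$ and, at each endpoint, the unit tangents differ by at most $\eta$. Call it \emph{strictly tight} if these inequalities are strict, and \emph{nearly tight} if it is within distance $t_0$ of a tight pair.

Near a pair that is not strictly tight there is a local field of moves with norm at most $1$ and gain at least $\eta/5$. We call these fields \emph{coarse}. Near strictly tight pairs we will prescribe other local fields of moves, called \emph{fine}, and we restrict them to the region where the strict inequalities hold. Given a compact $\Omega\subset P_{ij}$, a \emph{field adapted to $\Omega$} is a finite sum $\sum\lambda_\alpha V_\alpha$ of coarse and fine fields, where the cutoffs $\lambda_\alpha\geq0$ satisfy $\sum\lambda_\alpha\leq1$, with equality on $\Omega$. Its flow is monotone.

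Consider any concatenation of trajectories of such fields inside $P_{ij}$. As $\rho$ increases by at most $2\ve$, the time integral of the coarse cutoffs is at most $10\ve/\eta$. Hence:

\begin{itemize}
\item[(C)] The coarse fields displace each vertex by at most $t_0$ in total. In particular, a pair that has once been tight remains nearly tight.
\end{itemize}

\subsection{Two kinds of pairs}\label{kinds}

\begin{lemma}\label{unique}
For every $b$ there is $R(b)\in\mathbb N$, independent of $m$, with the following property. If $x,y$ are within $\eta$ of taut polygons, then any two $8\delta$-matchings of $x$ with $y$ of shift at most $b$, on an interval of length at least $R(b)$, are equivalent.
\end{lemma}

\begin{proof}
We may assume that $x,y$ are taut and that $\theta,\theta'$ are $9\delta$-matchings on an interval of length $R$. If they are not equivalent, then, after exchanging them, $1/2\leq\theta'-\theta\leq2b$. Thus $s=\theta'\circ\theta^{-1}$ is an $18\delta$-matching of $y$ with itself, on an interval of length at least $R/2$, and $1/2\leq s(t)-t\leq2b$.

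Suppose this happens with $R\to\infty$. The angles of $y$ add up to at most $3\eta$, so there are subintervals of length tending to infinity on which their sum tends to zero. In the limit we get a geodesic of $\tM$ that is $36\delta$-matched with itself by a function with $s(0)\geq1/2$. By (E) it is closed, contradicting (H).
\end{proof}

A matching is \emph{full} if it maps $[0,m]$ onto $[0,m]$. By (M2), any two full $20\delta$-matchings of a nearly tight pair are equivalent.

\begin{lemma}\label{fullimprove}
A nearly tight pair with a full $20\delta$-matching has a full $\delta$-matching.
\end{lemma}

\begin{proof}
Prolong both polygons by the same geodesic rays at the two ends, so that they remain $\nu$-straight. Extend the matching by the identity and apply Lemma \ref{improve}, choosing $s_0=0$ and $s_m=m$ in its proof.
\end{proof}

Fix $\ell$, and put $b=\ell+E+2$ and $R=R(b)$. The integers $a\geq\ell$ used below are bounded independently of $m$, and we take $m>2(a+R+2b)$ for all of them. Let $\Omega(a)$ be the closure of the set of nearly tight pairs in $P_{ij}$ that have a $5\delta$-matching on $J_a$ with shift at most $\ell$. Every pair in $\Omega(a)$ has a $6\delta$-matching $\theta$ of this kind. We call the pair \emph{full} if $\theta$ is equivalent on $J_a$ to a full $\delta$-matching, and \emph{split} otherwise.

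By Lemma \ref{unique} and (M2), this alternative depends neither on $\theta$ nor on $a$. It is also locally constant on $\Omega(a)$. Indeed, if a pair is within $\delta/2$ of a full pair, the two matchings of the latter are $8\delta$-matchings of the former, and Lemmas \ref{unique} and \ref{fullimprove} apply.

Now let $Q$ be $\ell$-controlled. Flow it for time $t_0$ along a field made of coarse fields only, adapted to the set of pairs that are not strictly tight. Let $Q_1$ be the part of the image that lies in $P_{ij}$. A trajectory that stays in $P_{ij}$ during this time must meet a tight pair. By (C), $Q_1\subset\Omega(\ell)$. Thus $Q_1$ is the disjoint union of a compact set $Q_1^s$ of split pairs and a compact set $Q_1^f$ of full pairs, and
\[
[Q_1]=[Q_1^s]\vee[Q_1^f].
\]
We deform the two parts separately.

\subsection{Deformation of split pairs}

A split pair admits a move of definite gain near one of its ends.

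\begin{lemma}\label{gain}
There is $\mu\in(0,\eta/5)$, independent of $a$ and $m$, with the following property. If $a\geq2b$, every strictly tight split pair in $\Omega(a)$ has a move of gain greater than $\mu$ that fixes the vertices with index in $J_{a+R+2b}$ and has norm less than $1$ on the vertices with index in $J_{a-b}$.
\end{lemma}

\begin{proof}
Suppose that there is no such move. Moves outside $J_{a-b}$ can be rescaled freely. So the unit tangents of $x$ and $y$ agree at both ends, and all their kinks outside $J_{a-b}$ vanish. Moreover, their kinks outside $J_{a+R+2b}$ have norm at most $2\mu$.

Thus $x$ and $y$ run along the same geodesic $\gamma$ up to the vertex $a-b$, and then turn by angles at most $6\mu$ during the next $R+3b$ edges. If $\mu$ is small in terms of $R$, $b$ and $\delta$, both stay $\delta/2$-close to $\gamma$ along these edges, when all three curves are parametrized by arclength. Identifying points at equal arclength from $x_0$ gives a $\delta$-matching $\theta_-$ on $[0,a+R]$. By \eqref{arclength} its shift is at most $E+1\leq b$. By Lemma \ref{unique} it is equivalent on $[a,a+R]$ to the matching $\theta$ of the pair.

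In the same way we get $\theta_+$ at the other end. Joining $\theta_-$, $\theta$ and $\theta_+$ by (M3) gives a full $12\delta$-matching equivalent to $\theta$. By Lemma \ref{fullimprove} the pair is full, a contradiction.
\end{proof}

Put $a_1=2b$ and $a_{r+1}=a_r+R+3b$. Let $V_r$ be a field adapted to the split part of $\Omega(a_r)$, whose fine fields have the properties in Lemma \ref{gain}. Flow $Q_1^s$ along $V_1,V_2,\dots$ in turn, each for time $\delta$.

Before stage $r$, no fine field has moved a vertex with index in $J_{a_r-b}$. During stage $r$ the fine fields move such a vertex by at most $\delta$. The original $\delta$-matching of the pair in $Q$, restricted to $J_{a_r}$, involves only these vertices. By (C) it is a $5\delta$-matching throughout stage $r$, and the pair remains nearly tight. So, as long as the pair is in $P_{ij}$, it lies in $\Omega(a_r)$, and it is split by local constancy. Consequently $\rho$ increases by at least $\mu\delta$ in each stage.

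After $r_*=\lceil2\ve/(\mu\delta)\rceil+1$ stages every pair has left $P_{ij}$. We have deformed $[Q_1^s]$ to the base point through pairs with a $5\delta$-matching on $J_{a_{r_*}}$ of shift at most $\ell$. The number $a_{r_*}$ does not depend on $m$.

\subsection{Deformation of full pairs}

Let $\Omega^f$ be the set of nearly tight pairs in $P_{ij}$ that have a full $\delta$-matching. By Lemma \ref{fullimprove} it is open and closed among the nearly tight pairs. Here the matching cannot be lost, but we must keep its shift bounded.

\begin{lemma}\label{lastkink}
Every strictly tight pair in $\Omega^f$, with full $\delta$-matching $\theta$, has a move that displaces only one vertex. This vertex is $x(t)$ or $y(\theta(t))$ for some $t$ with $|\theta(t)-t|\leq E+2$.
\end{lemma}

\begin{proof}
If the unit tangents differ at an endpoint, move that endpoint. Otherwise (H) implies that there is a nonzero kink. Take the one closest to the final point in arclength, among both polygons. By symmetry, say it is at $x_k$.

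If $y$ is at least as long as $x|_{[k,m]}$, then this geodesic arc is also the final part of $y$. The identification by arclength has shift at most $E+1$ by \eqref{arclength}. It agrees with $\theta$ at $m$, so it is equivalent to $\theta$. If $y$ is shorter, then $k\leq E+1$ by \eqref{arclength}, and we use (M1) and $\theta(0)=0$. In both cases $|\theta(k)-k|\leq E+2$.
\end{proof}

Take a field adapted to $\Omega^f$ whose fine fields extend these moves. Choose their domains so small that the lemma holds there with $E+3$ in place of $E+2$. By (C), a trajectory starting in $Q_1^f$ stays in $\Omega^f$ while it is in $P_{ij}$. The gain is positive on this compact set, so all these trajectories leave $P_{ij}$ in bounded time.

Along such a trajectory choose a full $\delta$-matching $\theta_s$ at each time $s$. Those at nearby times are equivalent. The shift of $\theta_0$ is at most $\ell+1$ on $J_\ell$, and hence at most $2\ell+1$ on $[0,m]$.

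Fix $t$, and suppose that at some time $t'=\theta_s(t)$ satisfies $|t'-t|\geq E+6$. As long as $\theta_s(t)$ stays within $1/2$ of $t'$, (M1) shows that no fine field moves the edges containing $x(t)$ and $y(t')$. By (C) we then have $d(x(t),y(t'))\leq2\delta$, which forces $|\theta_s(t)-t'|\leq100\delta$. So $\theta_s(t)$ stays this close to $t'$ from then on. It follows that the shift never exceeds $2\ell+E+8$.

\subsection{End of the proof of Proposition \ref{vanishing}}

Let $Q''\subset P_{ij}$ be the compact set swept out by the three deformations above. The inclusion $[Q]\to[Q'']$ is null-homotopic. Every pair in $Q''$ has a $5\delta$-matching on $J_{\ell''}$ of shift at most $\ell''$, where $\ell''=a_{r_*}+2\ell+E+8$. It remains to return to $N_i\times N_j$. Put
\[
Q'=P_{ij}\cap\Big(F_{t_0}(Q'')\cup\bigcup_{0\leq t\leq t_0}F_t(Q)\Big).
\]
By (N), $Q'\subset N_i\times N_j$. The matchings above are $6\delta$-matchings of the pairs in $Q'$. By Lemma \ref{improve}, $Q'$ is $\Lambda(\ell)$-controlled with $\Lambda(\ell)=\ell''+R_0+1$. The inclusion $[Q]\to[Q']$ is homotopic to $F_{t_0}$, which factors through $[Q]\to[Q'']$. Hence it is null-homotopic. \qed

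\section{A boundary operator without jumps}\label{algebra}

\subsection{Operators and their supports}

For fixed $m$, consider a sequence of smooth triangulations of $A$ with mesh tending to zero, in which the levels $\{S=L_j\}$ are subcomplexes. We omit the index of the triangulation. Let $C_j$ be the simplicial chain complex of $(A_j,\partial_-A_j)$, with boundary operator $\partial_0$. The chain complex of $(A,\partial_-A_0)$ is
\[
C=\bigoplus_jC_j,\qquad\partial=\partial_0+\partial_1,\qquad\partial_1(C_j)\subset C_{j-1}.
\]

An \emph{operator} $f:C_i\to C_j$ is a sequence of linear maps of fixed degree, one for each sufficiently fine triangulation. The support of such a map is the union of the products $e\times e'$, where the simplex $e'$ occurs in $f(e)$. The operator is \emph{carried} by a compact set $Q\subset A_i\times A_j$ if its supports eventually lie in any given neighborhood of $Q$. If $f$ is carried by $Q$ and $f'$ by $Q'$, then by compactness $f'f$ is carried by
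\[
Q\cdot Q'=\{(x,z):(x,y)\in Q\text{ and }(y,z)\in Q'\text{ for some }y\}.
\]
We write $[\partial_0,f]=\partial_0f+f\partial_0$, and call $f$ \emph{closed} if this vanishes.

\begin{lemma}\label{duality}
Let $Q,Q''\subset Q'$ be compact subsets of $A_i\times A_j$. Suppose that the inclusion $[Q]\to[Q']$ is homotopic to a map into $[Q'']$. Then every closed operator $f$ carried by $Q$ has the form $f=f''+[\partial_0,h]$, with $f''$ carried by $Q''$ and $h$ carried by $Q'$. In particular $f=[\partial_0,h]$ if $Q''$ is empty.
\end{lemma}

\begin{proof}
We use the cellular form of Lefschetz duality. The blocks dual to the simplices of $A_i$ not contained in $\partial_-A_i$ decompose, relative to $\partial_+A_i$, the complement $A_i'$ of a thin collar of $\partial_-A_i$. Their chain complex is the dual of $C_i$. Send the elementary map $e\mapsto e'$ to the product of the dual block of $e$ with $e'$. This identifies $\operatorname{Hom}(C_i,C_j)$, with differential $[\partial_0,\cdot]$, with the cellular chain complex of $A_i'\times A_j$ relative to $\Ex$. Supports correspond up to an error that tends to zero with the mesh.

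Fix compact polyhedral neighborhoods $O''\subset O'$ of $Q''$ and $Q'$. By hypothesis, the finite dimensional space $H^*([O'],[O''])$ restricts to zero in the reduced \v Cech cohomology of $[Q]$. By continuity of \v Cech cohomology \cite[Ch.~6]{Sp}, it restricts to zero on $[O]$ for some polyhedral neighborhood $O\subset O'$ of $Q$. Dually, every cycle in $O$ relative to $\Ex$ is homologous within $O'$ to a relative cycle in $O''$.

For fine triangulations this applies to $f$. Push the homology and the new cycle into $A_i'\times A_j$, and apply cellular approximation, keeping $f$ fixed. Points move by amounts that tend to zero with the mesh. This gives $h$ and $f''$ supported near $O'$ and $O''$. A diagonal argument, as $O'$ and $O''$ shrink, completes the proof.
\end{proof}

\subsection{Construction of the operator}

\begin{theorem}\label{model}
There is $\ell\in\mathbb N$ such that, for every sufficiently large $m$, there exist operators $D=\partial_0+\beta$ of degree $-1$ and $\Psi$ of degree $0$ on $C$ with the following properties:
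\begin{enumerate}
\item $D^2=0$, and $\Psi:(C,D)\to(C,\partial)$ is an isomorphism of chain complexes.
\item Each component $C_i\to C_j$ of $\beta$ is carried by an $\ell$-controlled set.
\item Each component $C_i\to C_j$ of $\Psi$ and of $\Psi^{-1}$ is carried by $P_{ij}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $Q$ and $Q'$ are $\ell$-controlled. Composing matchings gives every pair in $Q\cdot Q'$ a $2\delta$-matching on $J_{2\ell}$ of shift at most $2\ell$. By Lemma \ref{improve}, $Q\cdot Q'$ is $(2\ell+R_0+1)$-controlled. This is the step in which expansivity restores the control. Define
\[
\ell_1=1,\qquad\ell_k=\Lambda(2\ell_{k-1}+R_0+1),\qquad\ell=\ell_K .
\]
These numbers do not depend on $m$. Take $m$ so large that Proposition \ref{vanishing} applies at each of these steps.

We look for $\beta=\sum_{k\geq1}\beta_k$ and $\Psi=\sum_{k\geq0}\psi_k$, where $\psi_0=1$ and where $\beta_k,\psi_k$ map $C_i$ to $C_{i-k}$. The identities $D^2=0$ and $\partial\Psi=\Psi D$ amount to
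\begin{align}
[\partial_0,\beta_k]&=\sum_{0<h<k}\beta_h\beta_{k-h},\label{MC}\\
[\partial_0,\psi_k]&=\partial_1\psi_{k-1}+\sum_{0\leq h<k}\psi_h\beta_{k-h},\label{gauge}
\end{align}
for $1\leq k<K$. We solve these inductively, with $\beta_k$ carried by $\ell_k$-controlled sets and $\psi_k$ carried by the sets $P_{i,i-k}$.

Let $k=1$. The operator $\partial_1:C_i\to C_{i-1}$ is closed and is carried by $G=\{(x,x):S(x)=L_i\}$. The flow $F_t$ deforms $[G]$ within $[P_{i,i-1}]$ into $[F_{t_0}(G)\cap P_{i,i-1}]$. The last set is $1$-controlled, by (N) and because the identity is a $\delta$-matching of its pairs. Lemma \ref{duality} gives $\partial_1=\beta_1+[\partial_0,\psi_1]$, which solves both equations.

Let $k\geq2$. The right side of \eqref{MC} is closed: by the previous equations, its commutator with $\partial_0$ contains each triple product of the $\beta_h$ twice. Each of its components is carried by a $(2\ell_{k-1}+R_0+1)$-controlled set. Item 2 of Proposition \ref{vanishing} and Lemma \ref{duality} give $\beta_k$.

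Now form $D$ and $\Psi$ from the terms found so far, and put $\Theta=\partial\Psi+\Psi D$. Its terms that lower the slab index by less than $k$ vanish, and its $k$-th term is the right side of \eqref{gauge}. We have $\partial\Theta+\Theta D=\Psi D^2$, and $D^2$ lowers the index by more than $k$. So the $k$-th term of $\Theta$ is closed. Item 1 of Proposition \ref{vanishing} and Lemma \ref{duality} give $\psi_k$.

Finally, $(\Psi-1)^K=0$, so $\Psi^{-1}$ is a fixed polynomial in $\Psi$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{final}

If there are no conjugate points, all geodesics of $\tM$ minimize, so none is closed. Conversely, assume (E) and (H), and suppose that there are conjugate points. Put $E=E_0+3$, with $E_0$ from Proposition \ref{combing}.

Some geodesic segment in $\tM$ has positive excess, and this is an open condition on its initial vector. By Poincaré recurrence and superadditivity, there are geodesic segments of arbitrarily large excess. So we can fix $T\geq10E$ such that the open set
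\[
U_0=\{v\in T^1M:\text{a lift of }\gamma_v|_{[-T,T]}\text{ has excess less than }4E+6\}
\]
is not all of $T^1M$. Since $T^1M$ is a connected manifold of dimension $2n-1$,
\begin{equation}\label{zero}
H_{2n-1}(U_0)=0 .
\end{equation}
We will contradict this. Below, $O(\delta)$ denotes a quantity bounded by $\delta$ times a constant that depends only on $(M,g)$, $E$ and $T$. We take $\delta$ small with respect to these constants, and apply Theorem \ref{model} with $m>10(\ell+T)$.

\subsection{The central vector of an almost minimizing polygon}

Let $\mathcal G$ be the set of $x\in\bigcup_jN_j$ with $d(x_0,x_m)>m+1/2$. Such an $x$ is within $t_0$ of a taut polygon with the same endpoints, whose excess is at most $E$. By \eqref{arclength},
\begin{equation}\label{almost}
\big|d(x(s),x(t))-|s-t|\big|\leq E+1 .
\end{equation}
Put
\[
f_x(t)=\int_{t-T}^{t+T}\big(d(x_0,x(s))-d(x_m,x(s))\big)\,ds .
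\]
By \eqref{almost}, $f_x'\geq2T$, and $f_x$ has a unique zero $t_x$, which satisfies $|t_x-m/2|\leq E+1$. Let $v(x)$ be the outgoing unit tangent of $x$ at $t_x$, and put
\[
\lambda(x)=[v(x),x_0,x_m]\in Y:=(T^1\tM\times\tM\times\tM)/\Gamma .
\]

\begin{lemma}\label{center}
Suppose that $x,y\in\mathcal G$ have $\delta$-close endpoints and a $2\delta$-matching $\theta$ on $J_\ell$ of shift at most $\ell$. Then $d(\lambda(x),\lambda(y))=O(\delta)$.
\end{lemma}

\begin{proof}
By (M1), $d(x(t_x+s),y(\theta(t_x)+s))=O(\delta)$ for $|s|\leq T$. Thus $f_y(\theta(t_x))=O(\delta)$, and so $|t_y-\theta(t_x)|=O(\delta)$. As both polygons are $\nu$-straight, their tangents at these points are $O(\delta)$-close.
\end{proof}

Let $U\subset Y$ be the open set of $[v,p,q]$ such that
\[
d(p,q)>m,\qquad\max\{d(p,\gamma_v(-T)),\,d(q,\gamma_v(T))\}<\frac m2-T+2E+3 .
\]
For $x\in\mathcal G$ the points $\gamma_{v(x)}(\pm T)$ are $O(\delta)$-close to $x(t_x\pm T)$. By \eqref{almost}, $U$ contains the balls of radius $O(\delta)$ around $\lambda(x)$ that appear below. By the triangle inequality, $[v,p,q]\mapsto v$ maps $U$ into $U_0$.

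Let $\pi_B:U\to B\setminus\Delta$ be the map $[v,p,q]\mapsto[p,q]$. Move $p$ along $\sigma(p,\gamma_v(-T))$ and $q$ along $\sigma(q,\gamma_v(T))$. Both paths are shorter than $m/2$, so they do not meet. Hence $\pi_B$ is homotopic in $B\setminus\Delta$ to a map that factors through
\[
U_0\to B\setminus\Delta,\qquad v\mapsto[\gamma_v(-T),\gamma_v(T)].
\]
By \eqref{zero},
\begin{equation}\label{null}
(\pi_B)_*:H_{2n-1}(U)\to H_{2n-1}(B\setminus\Delta)\quad\text{is zero.}
\end{equation}

\subsection{A cycle of almost minimizing polygons}

Smooth the proper function $d(p,q)$ on $B$ and take a regular level. This gives a closed hypersurface $\Sigma\subset\{m+1<d<m+2\}$ that bounds a compact domain containing $\Delta$. Its class in $H_{2n-1}(B\setminus\Delta)$ is not zero. Otherwise this domain, added to a chain avoiding $\Delta$, would be a nonzero compact $2n$-cycle in the connected noncompact $2n$-manifold $B$.

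For $[p,q]\in\Sigma$, the polygon with vertices $\sigma(p,q)(i/m)$ satisfies $m+1<S<m+E$. We thus have a section $\Sigma\to A$ of $\pi$. Simplicial approximation gives a $(2n-1)$-cycle $\xi_0$ of $(C,\partial)$ with $[\pi_*\xi_0]=[\Sigma]$. Then $\xi_1=\Psi^{-1}\xi_0$ is a cycle of $(C,D)$. We apply only boundedly many operators to $\xi_0$, all carried by subsets of $P$. So, for fine triangulations, all chains below lie over $\{d>m+3/4\}$. There $S>m$, so no face is discarded by $\partial$.

We first move $\xi_1$ towards $\bigcup_jN_j$. The identity of $C_j$ is carried by the diagonal of $A_j$. Apply Lemma \ref{duality} to the deformation $(x,x)\mapsto(x,\Phi_tx)$, $0\leq t\leq t_0$. We obtain operators $\varphi$ and $H$ that preserve each $C_j$, with
\[
1=\varphi+[\partial_0,H].
\]
They are carried by the pairs in $A_j\times A_j$ of the form $(x,\Phi_{t_0}x)$ and $(x,\Phi_tx)$, $0\leq t\leq t_0$, respectively. Put
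\[
\xi=\xi_1+DH\xi_1=(\varphi+\beta H+H\beta)\xi_1 .
\]
By (N) and Theorem \ref{model}, the simplices of $\xi$ approach $\bigcup_jN_j$ as the mesh tends to zero.

Let $C'$ be the smallest subcomplex of $(C,D)$ that is spanned by simplices and contains $\xi$. Its simplices are reached from those of $\xi$ by at most $2n-1$ applications of $D$, so they approach $\bigcup_jN_j$ as well. Fix a sufficiently fine triangulation. For each simplex $e$ of $C'$ choose a nearby $x_e\in\mathcal G$. If $e'$ occurs in $De$, then $(x_e,x_{e'})$ is close to the diagonal or to an $\ell$-controlled set. Lemma \ref{center} gives
\begin{equation}\label{local}
d(\lambda(x_e),\lambda(x_{e'}))=O(\delta).
\end{equation}

We now define a chain map $\chi$ from $C'$ to the singular chains of $U$, with $\chi(e)$ supported in a ball of radius $O(\delta)$ around $\lambda(x_e)$. If $\dim e=0$, let $\chi(e)$ be the point $\lambda(x_e)$ multiplied by the augmentation of $\Psi e$. If $\dim e>0$, then by induction and \eqref{local}, $\chi(De)$ is a cycle in such a ball. When $\dim e=1$ it has augmentation zero, because $\Psi De=\partial\Psi e$. Small balls are contractible, so we can take for $\chi(e)$ a filling of $\chi(De)$ in that ball. There are only $2n$ steps, so the radii remain $O(\delta)$.

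The chain maps $(\pi_B)_*\chi$ and $\pi_*\Psi$ on $C'$ have the same augmentation. Both send $e$ into a ball of radius $O(\delta)$ around $\pi(x_e)$. The same induction shows that they are chain homotopic in $B\setminus\Delta$. Therefore
\[
(\pi_B)_*[\chi\xi]=[\pi_*\Psi\xi]=[\pi_*\xi_0]=[\Sigma]\neq0 .
\]
This contradicts \eqref{null} and proves Theorem \ref{thmA}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{thmA} there are no conjugate points. Ruggiero proved that an expansive geodesic flow of a closed manifold without conjugate points has a local product structure, has dense periodic orbits and is transitive \cite{Ru97}, and that it is topologically stable \cite{Ru96}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The space $(\tM,g_0)$ is Gromov hyperbolic, so local quasigeodesics at a large enough scale are quasigeodesics \cite[Ch.~3]{CDP}. In particular there is $L$ such that a bi-infinite unit speed curve is unbounded if all its subarcs of length at most $L$ have excess at most $1$. Let $g$ be sufficiently $C^1$-close to $g_0$. Then its geodesic segments of length at most $2L$ are $C^1$-close to geodesic segments of $g_0$, which minimize. Hence all geodesics of $(\tM,g)$ are unbounded, and Theorem \ref{thmA} applies.
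\end{proof}

We conclude with a remark on the remaining case of the conjecture.

\begin{remark}
Hypothesis (H) was used in Section \ref{global}, in Lemma \ref{unique}, and to find a move at every pair. A contractible closed geodesic produces pairs without moves: two polygons that run along it, one making one more turn than the other. The obstructions to solving \eqref{MC} and \eqref{gauge} then need not vanish, and we do not know how to treat them.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{AM} R. Assouline and M. Mazzucchelli. Klingenberg's theorem on Anosov geodesic flows. arXiv:2608.09668, 2026.

\bibitem{BW} R. Bowen and P. Walters. Expansive one-parameter flows. \emph{J. Differential Equations}, 12:180--193, 1972.

\bibitem{BH} M. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{CP} F. Carneiro and E. Pujals. Partially hyperbolic geodesic flows. \emph{Ann. Inst. H. Poincaré Anal. Non Linéaire}, 31:985--1014, 2014.

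\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos. \emph{Géométrie et théorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. AMS and International Press, 2009.

\bibitem{Gu} S. Guillermou. Sheaves and symplectic geometry of cotangent bundles. \emph{Astérisque}, 440, 2023.

\bibitem{JPR1} Y. de Jesus, L. P. Piñeyrúa and S. Romaña. Partially hyperbolic geodesic flow via conformal deformation. arXiv:2410.21519, 2024.

\bibitem{JPR2} Y. de Jesus, L. P. Piñeyrúa and S. Romaña. Robust transitivity of geodesic flows from metrics with conjugate points. arXiv:2607.03319, 2026.

\bibitem{Kl74} W. Klingenberg. Riemannian manifolds with geodesic flow of Anosov type. \emph{Ann. of Math.}, 99:1--13, 1974.

\bibitem{Kl78} W. Klingenberg. \emph{Lectures on closed geodesics}. Springer, 1978.

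\bibitem{Ma} R. Mañé. On a theorem of Klingenberg. In \emph{Dynamical systems and bifurcation theory}, Pitman Res. Notes Math. 160, pages 319--345, 1987.

\bibitem{Mi} J. Milnor. \emph{Morse theory}. Princeton University Press, 1963.

\bibitem{Pa} M. Paternain. Expansive geodesic flows on surfaces. \emph{Ergodic Theory Dynam. Systems}, 13:153--165, 1993.

\bibitem{Qu} F. Quinn. Ends of maps, I. \emph{Ann. of Math.}, 110:275--331, 1979.

\bibitem{Ru91} R. O. Ruggiero. On the creation of conjugate points. \emph{Math. Z.}, 208:41--55, 1991.

\bibitem{Ru94} R. O. Ruggiero. Expansive dynamics and hyperbolic geometry. \emph{Bol. Soc. Brasil. Mat.}, 25:139--172, 1994.

\bibitem{Ru96} R. O. Ruggiero. On a conjecture about expansive geodesic flows. \emph{Ergodic Theory Dynam. Systems}, 16:545--553, 1996.

\bibitem{Ru97} R. O. Ruggiero. Expansive geodesic flows in manifolds with no conjugate points. \emph{Ergodic Theory Dynam. Systems}, 17:211--225, 1997.

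\bibitem{Sp} E. Spanier. \emph{Algebraic topology}. McGraw-Hill, 1966.

\end{thebibliography}
\end{document}
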